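# Fractal uncertainty and spectral gaps for nonconformal Cantor sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every open quantum baker's map has a spectral gap. The dimension is arbitrary, the branches are arbitrary smooth expanding maps, and there is no condition on the pressure or on the Lyapunov exponents. The same argument gives a fractal uncertainty principle between any smooth Cantor repeller and any self-affine Cantor set, even if the two look like orthogonal lines at every small scale. As an application we extend the Bourgain–Dyatlov theorem on the Selberg zeta function to Schottky subgroups of $\mathrm{PGL}_{d+1}(\mathbb R)$. The ingredients are the mechanism behind Beurling's gap theorem and a rescaling argument of Yomdin type.

## 1. Introduction

### 1.1. Fractal uncertainty and lines

For $0<h<1$ let
$$\mathcal F_hf(\xi)=(2\pi h)^{-d/2}\int_{\mathbb R^d}e^{-ix\cdot\xi/h}f(x)\,dx,$$
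and write $X(h)$ for the closed $h$-neighborhood of a set $X$. Two compact sets $X,Y\subset\mathbb R^d$ satisfy a *fractal uncertainty principle* (FUP) if
$$\|1_{Y(h)}\mathcal F_h1_{X(h)}\|_{2\to2}\le Ch^\beta\quad\text{for some }\beta>0.\tag{1}$$
This notion is due to Dyatlov and Zahl [7], and Bourgain and Dyatlov [2] proved it for regular subsets of the line of dimension less than one.

In the plane (1) fails for two orthogonal segments. Cohen [4] showed that for self-similar Cantor sets in $\mathbb Z_N^2$ there is no other obstruction. Jin, Zhang and Zhang [9] allowed a different base in each coordinate, and Li and Zhang [11] did so in all dimensions. In $\mathbb R^d$, Cohen [5], building on Han and Schlag [8], proved (1) when one set is porous on balls and the other is porous on lines. The latter means that every segment of length $r\le1$ contains a point at distance $\gtrsim r$ from the set.

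These results suit dynamics which is conformal, or is given by a single diagonal matrix. A general hyperbolic system stretches different directions at different rates, and its Cantor sets need not be porous on lines. For example, let $X$ be the attractor of the four maps
$$(x,y)\mapsto\Big(\frac{x+(l\bmod2)}2,\ \frac{y+2l}7\Big),\qquad l=0,1,2,3,$$
and let $Y$ be its reflection in the diagonal. Both sets are totally disconnected and have box dimension greater than one. However, each piece of $X$ of generation $n$ comes within $7^{-n}$ of every point of a horizontal segment of length $2^{-n}$. The same is true of $Y$ with vertical segments. So the orthogonal line obstruction appears near every pair of points and at every small scale.

### 1.2. Nonconformal Cantor sets

A *smooth repeller* is a compact set $X\subset\mathbb R^d$ with $F(X)\subset X$, where $F$ is a $C^\infty$ map defined near $X$ and $|DF(x)v|>|v|$ for all $v\neq0$. A *self-affine Cantor set* is a compact set $Y$ which is a finite disjoint union
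$$Y=\bigsqcup_jS_j(Y),\qquad S_j(\xi)=L_j\xi+v_j,\qquad L_j\in\mathrm{GL}_d(\mathbb R),\quad\|L_j\|<1.$$
Every self-affine Cantor set is a totally disconnected smooth repeller.

**Theorem 1.** *Let $X\subset\mathbb R^d$ be a smooth repeller containing no nonconstant Lipschitz curve, and let $Y\subset\mathbb R^d$ be a self-affine Cantor set. Then $X$ and $Y$ satisfy (1).*

In particular any two self-affine Cantor sets satisfy an FUP, including the pair above. The matrices need not commute, and the two systems need not be related.

### 1.3. Open quantum baker's maps

The main use of FUP in open systems is to prove spectral gaps. Zworski [18, Conjecture 3] conjectured that hyperbolic trapping always produces one. This is known under a pressure condition, which says that the trapped set is thin [12]. Without that condition it is known for convex cocompact hyperbolic surfaces [2], planar obstacles [15] and negatively curved surfaces of infinite area [14]. In all three cases there is one unstable direction. For linear baker's maps it is known in dimension one [6], and in higher dimensions in the absence of orthogonal subspaces [4, 9, 11].

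We consider baker's maps with arbitrary smooth branches. Let
$$\operatorname{Op}_h(a)f(x)=(2\pi h)^{-d}\iint e^{i(x-y)\cdot\xi/h}a(x,\xi)f(y)\,dy\,d\xi.$$

**Definition.** An *open quantum baker's map* is an operator on $L^2(\mathbb R^d)$ of the form
$$B_hu=\sum_j\operatorname{Op}_h(a_j)^*\Big(m_j\,|\det D\psi_j|^{1/2}\,u\circ\psi_j\Big).$$
The sum is finite and the data are as follows.

- The $\psi_j:V_j\to U_j$ are $C^\infty$ diffeomorphisms between open subsets of $\mathbb R^d$, with $\|D\psi_j\|<1$. The sets $U_j$ are pairwise disjoint.
- The cutoffs $a_j\in C_c^\infty(V_j\times\mathbb R^d;[0,1])$ have pairwise disjoint supports.
- The $m_j$ are measurable functions with $|m_j|\le1$. They may depend on $h$ in any way.

When $m_j=e^{i\tau_j/h}$ with $\tau_j$ smooth and real, $B_h$ quantizes the symplectic map
$$(\psi_j(x),\xi)\mapsto\big(x,\ D\psi_j(x)^T\xi+\nabla\tau_j(x)\big),$$
which sends disjoint vertical strips to disjoint curved horizontal strips. The following is our main result.

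**Theorem 2.** *For every open quantum baker's map there are $\beta,C,h_0>0$, independent of the $m_j$, such that*
$$\|B_h^n\|_{2\to2}\le Ch^{-3}e^{-\beta n}\qquad\text{for all }n\ge0,\ h<h_0.$$
*In particular the spectral radius of $B_h$ is at most $e^{-\beta}$, and*
$$\|(B_h-\lambda)^{-1}\|_{2\to2}\lesssim h^{-3}\qquad\text{for }|\lambda|\ge e^{-\beta/2}.\tag{2}$$

As a special case, the condition on lines can be dropped from the spectral gap theorem of [4]. It is needed for the discrete FUP, but the cutoff in the baker's map breaks every line. We recall the definition of $B_N$ in §5.1.

**Corollary.** *For every dimension, base, alphabet and cutoff, the discrete baker's maps $B_N$ of [4, 6] satisfy $\limsup_{N\to\infty}\max\{|\lambda|:\lambda\in\operatorname{Sp}(B_N)\}<1$.*

*Remark.* Theorem 2 does not settle Zworski's conjecture. We need no regularity of the unstable lamination, but we do use that the stable leaves are the fibers $x=\text{const}$ of a smooth fibration. Scattering by convex obstacles in $\mathbb R^3$ lacks this structure in general and is not covered. We also do not prove (1) for two arbitrary nonlinear Cantor repellers.

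### 1.4. An application to zeta functions

Let $\Gamma\subset\mathrm{PGL}_{d+1}(\mathbb R)$ be freely generated by $\gamma_1,\dots,\gamma_r$, $r\ge2$, and let $\mathcal S=\{\gamma_i^{\pm1}\}$. We call $\Gamma$ a *projective Schottky group* if there are disjoint compact properly convex bodies $W_\gamma\subset\mathbb P^d$ and disjoint nonempty compact sets of hyperplanes $W_\gamma^*$, indexed by $\gamma\in\mathcal S$, such that

- $\gamma(W_\eta)\subset\operatorname{int}W_\gamma$ and $\gamma(W^*_\eta)\subset W^*_\gamma$ whenever $\eta\ne\gamma^{-1}$;
- no hyperplane in $W^*_\gamma$ meets $W_\eta$ when $\eta\neq\gamma$.

For $\gamma\in\Gamma\setminus\{1\}$ let $\mu_1,\dots,\mu_d$ be the eigenvalues of the derivative of $\gamma$ at its attracting fixed point. For large $\operatorname{Re}s$ set
$$Z_\Gamma(s)=\prod_{[\gamma]}\ \prod_{k\in\mathbb Z_{\ge0}^d}\big(1-|\mu_1\cdots\mu_d|^s\mu_1^{k_1}\cdots\mu_d^{k_d}\big),$$
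where $[\gamma]$ runs over the primitive conjugacy classes. By Ruelle [13], $Z_\Gamma$ extends to an entire function.

**Theorem 3.** *For every projective Schottky group there is $\beta>0$ such that $Z_\Gamma$ has only finitely many zeros in $\operatorname{Re}s\ge\frac12-\beta$.*

For $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$, $Z_\Gamma$ is the Selberg zeta function and Theorem 3 is the result of Bourgain and Dyatlov [2]. For $d\ge2$ the action is in general neither conformal nor affine.

### 1.5. Sketch of the argument

Suppose that a state $f$ loses almost no mass under $B_h^*$. This operator contracts positions toward a repeller $X$, so $f$ lives at distance $O(h)$ from $X$.

Because little mass is lost, $f$ has almost no frequency content between the supports of the $a_j$. We may therefore change the cutoffs there at no cost. For each distance $rh$ we pick the Gaussian smoothing that is best at that distance. It follows that $f$ decays like $e^{-c\operatorname{dist}(x,X)/h}$ over as long a range as we wish. But $f$ has bounded frequency, so its logarithmic integral is bounded below. These facts are incompatible if $X$ has holes at many scales just above $h$. This is the mechanism of Beurling's gap theorem [10, Chapter VII]. It needs only round holes, and it does not use the Beurling–Malliavin theorem.

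It remains to find the holes. Without conformality there is no bounded distortion, and an iterate of $F$ may fold a small ball many times. Following Yomdin [16], we record the first time at which the iterates of a ball stop being small in $C^k$. If this time changes by a bounded amount when the ball is enlarged, then the ball contains a hole. (Compare the geometric times of Burguet [3].) From this stopping time we build an escape function which decreases rapidly wherever holes are missing. Thus at each step either the state leaks or its weight decreases.

### 1.6. Organization

Section 2 contains two lemmas on frequency cutoffs. In §3 we prove Theorems 1 and 2, assuming the main Lemma 3, which provides the escape function. That lemma is proved in §4. In §5 we deduce the Corollary and Theorem 3.

## 2. Two lemmas on frequency cutoffs

Let $a_j\in C^\infty(\mathbb R^{2d};[0,1])$ be finitely many symbols with bounded derivatives. Assume that they are supported in $|\xi|\le R$ and that their supports are a positive distance apart. Put
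$$A_j=\operatorname{Op}_h(a_j),\qquad Af=(A_jf)_j,\qquad\|Af\|^2=\sum_j\|A_jf\|^2,$$
with $L^2$ norms. We use the standard composition formula and the sharp Gårding inequality [17, Chapter 4]. They give $\|A\|\le1+Ch$. Integration by parts gives the kernel bound
$$|A_j(x,y)|\le C_Nh^{-d}(1+|x-y|/h)^{-N}\qquad\text{for all }N.\tag{3}$$
We measure the mass lost under $A$ by
$$\ell(f)=\max\big(0,\|f\|^2-\|Af\|^2\big)^{1/2}.$$
The first lemma says that $A$ has exponentially small tails on states that lose no mass.

**Lemma 1.** *There are $c,C>0$, depending only on the symbols, such that for every $r>0$, every $h<h_0(r)$ and every measurable set $S$,*
$$\|1_SAf\|\le\|1_{S(rh)}f\|+Ce^{-cr}\|f\|+C\ell(f).$$

*Proof.* Choose $g>0$ and symbols $\chi_j$ with the same properties as the $a_j$, such that $\chi_j=1$ on the $g$-neighborhood of $\operatorname{supp}a_j$. Let $b_j$ be the convolution of $\chi_j$, in $\xi$, with the Gaussian probability density proportional to $e^{-r|\xi|^2/2}$. Then $b_j\ge0$, $\sum_jb_j\le1$, and $1-b_j\le Ce^{-cr}$ on $\operatorname{supp}a_j$.

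We claim that
$$\sum_j(a_j-b_j)^2\le2\Big(1-\sum_ja_j^2\Big)+Ce^{-2cr}.$$
On $\operatorname{supp}a_i$ the left side is at most $2(1-a_i)^2+3(1-b_i)^2$, and outside all the supports it is at most $1$. This proves the claim. With $A'=(\operatorname{Op}_h(b_j))_j$, the sharp Gårding inequality now gives
$$\|Af-A'f\|^2\le2\ell(f)^2+\big(Ce^{-2cr}+O_r(h)\big)\|f\|^2,\qquad\|A'\|\le1+O_r(h).$$

The kernel of $\operatorname{Op}_h(b_j)$ is the kernel of $\operatorname{Op}_h(\chi_j)$ multiplied by $e^{-|x-y|^2/(2rh^2)}$. For $|x-y|>rh$ this factor is at most $e^{-r/2}$. By Schur's test,
$$\|1_SA'f\|\le(1+O_r(h))\|1_{S(rh)}f\|+Ce^{-r/2}\|f\|.$$
We combine these bounds, and take $h$ so small that the terms $O_r(h)$ are absorbed in the exponential term. ∎

The second lemma is a weighted form of the finiteness of the logarithmic integral.

**Lemma 2.** *There is a probability density $P$ on $\mathbb R^d$ with $P(y)\ge c(1+|y|)^{-d-1}$ such that the following holds. Let $P_h(y)=h^{-d}P(y/h)$. For every bounded measurable $\omega\ge0$,*
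$$\|e^{P_h*\omega}Af\|\le C\|e^\omega Af\|+Che^{\sup\omega}\|f\|,$$
*where $C$ depends only on the symbols.*

*Proof.* Up to an error $O(h)\|f\|$ in $L^2$, each $A_jf$ equals a function $u$ with $\operatorname{supp}\mathcal F_hu\subset\{|\xi|\le R'\}$, where $R'=R+1$. After rescaling to $h=1$, it suffices to show
$$\|e^{P*\omega}u\|\le e^{R'}\|e^\omega u\|.$$

Fix $x$ and a unit vector $v$. The function $\log|u(x+\zeta v)|-R'|\operatorname{Im}\zeta|$ is subharmonic and bounded above in the upper and lower half planes. Hence it is at most the Poisson integral of its boundary values. Apply the sub-mean-value inequality to $\log|u(x+\zeta v)|$ on the circle $|\zeta|=1$. This gives
$$\log|u(x)|\le R'+\int_{\mathbb R}p(t)\log|u(x+tv)|\,dt,\qquad p(t)=\frac1{2\pi^2}\int_0^{2\pi}\frac{|\sin\vartheta|}{|t-e^{i\vartheta}|^2}\,d\vartheta.$$
Here $p$ is an even probability density and $p(t)\ge c(1+|t|)^{-2}$.

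Averaging over $v$, we get $\log|u|\le R'+P*\log|u|$, where $P(y)=c_d\,p(|y|)|y|^{1-d}$. Add $P*\omega$ to both sides and apply Jensen's inequality:
$$|u|^2e^{2P*\omega}\le e^{2R'}\,P*\big(|u|^2e^{2\omega}\big).$$
Integrating in $x$ completes the proof. ∎

## 3. The main argument

### 3.1. A common setting

Both theorems concern a function that is repeatedly cut in frequency and then contracted in position. In each case we define a disjoint union $\Omega$ of copies of $\mathbb R^d$, a closed set $Z\subset\Omega$, symbols $a_j$ as in §2, and maps $\psi_j:\Omega_j\to\Omega$. Here $\Omega_j\subset\Omega$ is the projection of $\operatorname{supp}a_j$ to the $x$ variable. Operators, distances and convolutions are taken in each copy separately. Lemmas 1 and 2 hold on $\Omega$ with the same proofs.

**Case 1 (Theorem 1).** We may assume that $X$ and $Y$ are nonempty. Fix $\varepsilon_1>0$ such that the sets $S_j(Y(\varepsilon_1))$ are disjoint. Choose $a_j(\xi)\in C_c^\infty(\mathbb R^d;[0,1])$ equal to $1$ on these sets and with disjoint supports. For a finite word $w=w_1\cdots w_t$ put $L_w=L_{w_1}\cdots L_{w_t}$ and $S_w=S_{w_1}\circ\cdots\circ S_{w_t}$. Let
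$$\Omega=\mathbb R^d\times\{\text{finite words}\},\qquad Z=\bigcup_w(L_w^TX)\times\{w\},\qquad\psi_j(x,w)=(L_j^Tx,wj).$$
Fix $\theta$ with $\max_j\|L_j\|<\theta<1$.

**Case 2 (Theorem 2).** Let $V_j'$ be the closed $\varepsilon_1$-neighborhood of the projection of $\operatorname{supp}a_j$, with $\varepsilon_1$ so small that $V_j'\subset V_j$. Fix $\theta$ with $\max_j\max_{V_j'}\|D\psi_j\|<\theta<1$. Put $F=\psi_j^{-1}$ on $U_j$, and let
$$X_0=\mathbb R^d,\qquad X_{n+1}=\bigcup_j\psi_j(V_j'\cap X_n),\qquad X=\bigcap_nX_n.$$
Then $X$ is a smooth repeller for $F$.

The set $X$ is totally disconnected. To see this, let $C\subset X$ be connected. Each $F^n(C)$ lies in a single one of the sets $\psi_j(V_j')$. For a small $\varepsilon$, each $\psi_j$ is $\theta$-Lipschitz on subsets of $V_j'$ of diameter at most $\varepsilon$. Cover $F^n(C)$ by $N_0$ subsets of diameter at most $\varepsilon$, with $N_0$ independent of $n$, and pull them back. This gives $\operatorname{diam}C\le N_0\theta^n\varepsilon$ for every $n$.

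Assume for now that $X\ne\emptyset$, and set $\Omega=\mathbb R^d$ and $Z=X$. Choose $\varphi\in C_c^\infty(\mathbb R^d;[0,1])$ equal to $1$ near $X$ and supported in $X(\varepsilon_1)$. We replace $a_j$ by $\varphi(x)a_j$, and justify this in §3.3. If $x\in\Omega_j$ and $y$ is a nearest point of $X$, the segment $[x,y]$ now lies in $V_j'$, and $\psi_j(y)\in X$.

In both cases let $\delta(x)=\operatorname{dist}(x,Z)/h$. By construction,
$$\delta(\psi_jx)\le\theta\,\delta(x)\qquad\text{for }x\in\Omega_j.\tag{4}$$
We call a sequence $f_0,f_1,\ldots\in L^2(\Omega)$ an *orbit* if
$$\|\Phi f_{t+1}\|^2\le\sum_j\|(\Phi\circ\psi_j)A_jf_t\|^2\qquad\text{for all measurable }\Phi\ge0.\tag{5}$$

Our main lemma gives a weight which drops sharply at every point where $Z$ lacks holes.

**Lemma 3.** *In both cases there is $C_0>0$ with the following property. For every $K_1>0$ there is $\kappa\ge1$ such that, for every $M\ge1$ and all small $h$, there is a function $G:\Omega\to[0,C_0\log(1/h)]$ satisfying:*

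1. *$|G(x)-G(y)|\le\kappa\log\big(1+\frac{|x-y|}{Mh}\big)$ for $x,y$ in the same copy of $\mathbb R^d$.*
2. *$G(\psi_jx)\le G(x)+2$ for $x\in\Omega_j$.*
3. *If $x\in\Omega_j$ and $G(\psi_jx)>G(x)-K_1$, then $\big(P_h*\min(\delta,\rho)\big)(x)\ge\Theta(\rho)$ for all $\rho\ge1$.*

*Here $\Theta$ does not depend on $h$, and $\Theta(\rho)\to\infty$ as $\rho\to\infty$.*

### 3.2. Decay of orbits

**Proposition.** *For every $K\ge1$ there is $0<s\le1/C_0$ such that, for small $h$, every orbit satisfies*
$$\|f_t\|\le4h^{-C_0s}e^{-Kst}\|(1+\delta)f_0\|\qquad\text{for all }t\ge0.$$

*Proof.* Take $\kappa$ from Lemma 3 with $K_1=2K+2$, and fix $\theta_1\in(\theta,1)$. We will choose, in this order, a number $M$, large integers $\rho$ and $l$, a small number $s$, and an upper bound for $h$. The constants $C,C_1,C_2,c_1$ below depend only on the symbols and on $\theta,\theta_1$.

**Step 1: the weighted orbit.** Let $g_t=e^{sG}f_t$ and $A_s=e^{sG}Ae^{-sG}$. If $s\kappa\le1$, part 1 of Lemma 3 gives
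$$|e^{s(G(x)-G(y))}-1|\le\frac{s\kappa|x-y|}{Mh}.$$
By (3) and Schur's test, $\|A_s-A\|\le Cs\kappa/M$, and the commutators $[\delta,A]$ and $[\delta,A_s]$ have norm at most $C$. Fix $M\ge1$ so that $\|A_s-A\|\le s$. For small $h$ we then have $\|A_s\|\le1+2s$.

Put $\Delta_j=G\circ\psi_j-G$, so that $\Delta_j\le2$. In vector notation, (5) becomes
$$\|\Phi g_{t+1}\|\le\|(\Phi\circ\psi)\,e^{s\Delta}A_sg_t\|.\tag{6}$$
Let $u_t=e^{Kst}\|g_t\|$ and $v_t=e^{Kst}\|\delta g_t\|$. Apply (6) with $\Phi=1$ and with $\Phi=\delta$, and use (4). For small $s$,
$$u_{t+1}\le e^{(K+4)s}u_t,\qquad v_{t+1}\le\theta_1v_t+Cu_t.\tag{7}$$

We may assume $u_0+v_0=1$. Since $0\le G\le C_0\log(1/h)$, it suffices to prove that $u_t\le2$ for all $t$. Suppose instead that $T+1$ is the first index with $u_{T+1}>2$.

Write $o(1)$ for a quantity which, once $\rho$ and $l$ are fixed, can be made arbitrarily small by taking $s$ and then $h$ small. By (7) we have $T\ge l$, and
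$$u_t=2+o(1)\quad(T-l\le t\le T+1),\qquad v_t\le C\quad(t\le T).$$
Now multiply the orbit by a constant so that $\|g_T\|=1$. By (6), $\|g_{t+1}\|\le e^{2s}(\|Ag_t\|+s\|g_t\|)$. It follows that for $T-l\le t\le T$,
$$\|g_t\|=1+o(1),\qquad\ell(g_t)=o(1),\qquad\|\delta Ag_t\|\le C.\tag{8}$$

**Step 2: exponential decay away from $Z$.** Let $\sigma_t(r)=\|1_{\{\delta\ge r\}}Ag_t\|$ and $q=\theta_1/\theta>1$. Fix $r\ge1$ and let $T-l\le t<T$. Lemma 1, at distance $(1-\theta_1)rh$, and (8) give
$$\sigma_{t+1}(r)\le\|1_{\{\delta\ge\theta_1r\}}g_{t+1}\|+Ce^{-c_1r}+o(1).$$
By (4), $\delta\circ\psi_j\ge\theta_1r$ implies $\delta\ge qr$. So (6) yields
$$\sigma_{t+1}(r)\le\sigma_t(qr)+Ce^{-c_1r}+o(1).$$
We iterate this $l$ times. By (8), $\sigma_{T-l}(q^lr)\le Cq^{-l}$, and therefore
$$\sigma_T(r)\le Cq^{-l}+C_1e^{-c_1r}+o(1).$$
Given $\rho$, choose $l$ large and then $s$ and $h$ small, so that $\sigma_T(r)\le2C_1e^{-c_1r}$ for $r=1,\dots,\rho$. Only finitely many distances have been used in Lemma 1.

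Set $\omega=\frac{c_1}2\min(\delta,\rho)$. Then
$$\|e^\omega Ag_T\|^2\le\sum_{r=0}^\rho e^{c_1(r+1)}\sigma_T(r)^2\le C.$$
For small $h$, Lemma 2 gives
$$\|e^{P_h*\omega}Ag_T\|\le C_2.\tag{9}$$
The constant $C_2$ does not depend on $\rho$.

**Step 3: the weight decreases.** Let $E$ be the set of $x$ for which $x\in\Omega_j$ and $\Delta_j(x)>-K_1$ for some $j$. By part 3 of Lemma 3, $P_h*\omega\ge c_1\Theta(\rho)/2$ on $E$. We choose $\rho$ so that $C_2e^{-c_1\Theta(\rho)/2}\le\frac12$. Then (9) gives $\|1_EAg_T\|^2\le\frac14$. For small $h$ we also have $\|Ag_T\|^2\le1+s^2$. Hence
$$\|e^{s\Delta}Ag_T\|^2\le e^{-2K_1s}(1+s^2)+\tfrac14\big(e^{4s}-e^{-2K_1s}\big)=1-(3K+2)s+O_K(s^2).$$
By (6), for small $s$,
$$\|g_{T+1}\|\le\|e^{s\Delta}Ag_T\|+se^{2s}\le1-\tfrac32Ks+O_K(s^2)<e^{-Ks}.$$
Thus $u_{T+1}<u_T$, which contradicts the choice of $T$. ∎

### 3.3. Proofs of Theorems 1 and 2 assuming Lemma 3

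*Proof of Theorem 1.* Let $f$ be supported in $X(h)$. Define $f_\emptyset=f$ and
$$\mathcal F_hf_{wj}=|\det L_j|^{1/2}\,(a_j\,\mathcal F_hf_w)\circ S_j.$$
The measure $|f_{wj}|^2dx$ is the image of $|A_jf_w|^2dx$ under $L_j^T$. So the functions $f_t=(f_w)_{|w|=t}$ form an orbit in Case 1, and $\|(1+\delta)f_0\|\le2\|f\|$.

Each $S_j$ maps $Y(\varepsilon_1)$ into itself, and $a_j=1$ on the image. Hence $\mathcal F_hf_w=|\det L_w|^{1/2}(\mathcal F_hf)\circ S_w$ on $Y(\varepsilon_1)$. There is $c_0\in(0,1)$ such that, for small $h$ and $t=\lfloor c_0\log(1/h)\rfloor$, the sets $S_w(Y(\varepsilon_1))$ with $|w|=t$ cover $Y(h)$. For this $t$,
$$\|1_{Y(h)}\mathcal F_hf\|\le\|f_t\|.$$
The Proposition with $K=(C_0+1)/c_0$ bounds the right side by $Ch^s\|f\|$. ∎

*Proof of Theorem 2.* The function $B_h^*f$ vanishes outside $\bigcup_jU_j$, and on $V_j$ we have
$$|\det D\psi_j|^{1/2}\,(B_h^*f)\circ\psi_j=\overline{m_j}\,\operatorname{Op}_h(a_j)f.\tag{10}$$
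In particular $\|B_h\|\le1+Ch$. By (3), (10) and induction on $n$, the operator $(B_h^*)^n$ is $O(h^\infty)$ when restricted to the complement of any fixed neighborhood of $X_n$ in its range. Here $n$ is fixed and the bound is uniform in the $m_j$. If $X=\emptyset$, then $X_n=\emptyset$ for some $n$, and the theorem follows.

Otherwise choose $n_0\ge1$ such that $\varphi=1$ near $X_{n_0}$. Let $\tilde B_h$ be the baker's map with cutoffs $\varphi a_j$. Then $(B_h^*-\tilde B_h^*)(B_h^*)^{n_0}=O(h^\infty)$. Telescoping gives
$$(B_h^*)^{n_0+t}=(\tilde B_h^*)^t(B_h^*)^{n_0}+O(h^\infty)\qquad\text{for }t=O(\log(1/h)).$$By (10), $f_t=(\tilde B_h^*)^t(B_h^*)^{n_0}f$ is an orbit in Case 2. Its first term is supported in a fixed compact set, on which $\delta\le C/h$. The Proposition with $K=1$ gives $\|f_t\|\le Ch^{-2}e^{-st}\|f\|$.

Take $n_1=\lceil6s^{-1}\log(1/h)\rceil$. For small $h$ we obtain $\|B_h^{n_1}\|\le e^{-sn_1/2}$. Also $\|B_h^n\|\le2$ for $n\le n_1$. Submultiplicativity now gives
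$$\|B_h^n\|\le2e^{-s(n-n_1)/2}\le Ch^{-3}e^{-sn/2}.$$
The bound (2) follows from the Neumann series. ∎

## 4. Proof of the main lemma

In both cases $X$ is a smooth repeller for a map $F$ and contains no nonconstant Lipschitz curve. Let $\Lambda=\max_X\|DF\|$. Given $K_1$, fix $\kappa\ge1$ and then an integer $k\ge2$ with
$$\kappa\log(1/\theta)\ge K_1+2,\qquad\Lambda^{2\kappa+1}<e^k.\tag{11}$$
Let $0<\varepsilon_0<1$ be small, depending on $k$. In particular, $F$ is defined and expanding on $X(2\varepsilon_0)$.

### 4.1. A stopping time for ellipsoids

Let $\mathbb B$ be the closed unit ball. Call a smooth map $\phi:\mathbb B\to\mathbb R^d$ *small* if
$$\phi(\mathbb B)\subset X(2\varepsilon_0)\quad\text{and}\quad\sup_{\mathbb B}\|D^i\phi\|\le\varepsilon_0\ \text{ for }1\le i\le k,$$
where we use the operator norms of multilinear maps. For an ellipsoid $E=\alpha(\mathbb B)$, with $\alpha$ affine and invertible, let $n(E)$ be the least $n\ge0$ for which $F^n\circ\alpha$ is not small. This does not depend on the choice of $\alpha$.

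An affine map of $\mathbb B$ into itself has derivative of norm at most $1$, so precomposing with it preserves smallness. Thus
$$E\subset E'\ \Longrightarrow\ n(E)\ge n(E').\tag{12}$$
Since $F$ expands every vector at a definite rate, there is $C_0$, independent of $k$ and $\varepsilon_0$, such that
$$n(E)\le C_0\log(1/h)\qquad\text{if }\operatorname{diam}E\ge h\text{ and }h\le\tfrac12.\tag{13}$$

Write $eE$ for the dilate of $E$ by the factor $e$ about its center. The next lemma finds a hole of the same shape as $E$, however eccentric $E$ may be.

**Lemma 4.** *There is $0<\nu\le1$ with the following property. If $E=\alpha(\mathbb B)$ satisfies $n(E)-n(eE)\le2\kappa$, then $\alpha(B(z,\nu))\cap X=\emptyset$ for some $z\in\mathbb B$.*

*Proof.* First suppose that $n(eE)=0$. If $\|D\alpha\|\le\varepsilon_0/e$, then $eE$ has diameter at most $2\varepsilon_0$ and is not contained in $X(2\varepsilon_0)$. So it misses $X$ altogether.

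Suppose instead that $\|D\alpha\|>\varepsilon_0/e$. There is $c>0$ such that every segment of length $b\ge\varepsilon_0/e$ contains a point at distance more than $cb$ from $X$. For large $b$ this holds because $X$ is bounded. For bounded $b$ it follows by compactness, because $X$ contains no segment. Applying it to the longest axis of $E$ gives the hole.

Now suppose that $n(eE)\ge1$. Put
$$\phi=F^{n(eE)-1}\circ\alpha,\qquad p=n(E)-n(eE)+1\le2\kappa+1.$$
Then $\phi$ is defined on $e\mathbb B$, and
$$\sup_{e\mathbb B}\|D^i\phi\|\le\varepsilon_0e^{-i}\quad(1\le i\le k),\qquad F^p\circ\phi|_{\mathbb B}\text{ is not small}.\tag{14}$$
We claim that $\phi(\mathbb B)$ contains a point at distance at least $\eta$ from $X$, for a constant $\eta>0$ independent of $E$.

If not, there is a sequence $\phi_m$ satisfying (14), with the same $p$, such that $\sup_{\mathbb B}\operatorname{dist}(\phi_m,X)\to0$. By Arzelà–Ascoli we may assume that it converges in $C^{k-1}(\mathbb B)$. The limit is a Lipschitz map into $X$, so it is constant. Hence $D^i\phi_m\to0$ uniformly for $1\le i<k$.

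It follows that $F^p\circ\phi_m$ tends to a point of $X$, and that its derivatives of order less than $k$ tend to zero. In the chain rule for the $k$th derivative, every term tends to zero except $DF^p(\phi_m)D^k\phi_m$. By (11) and (14),
$$\limsup_m\ \sup_{\mathbb B}\|D^k(F^p\circ\phi_m)\|\le\Lambda^pe^{-k}\varepsilon_0<\varepsilon_0.$$
So $F^p\circ\phi_m$ is small for large $m$. This contradicts (14) and proves the claim.

Choose $z\in\mathbb B$ with $\operatorname{dist}(\phi(z),X)\ge\eta$, and let $\nu\le\min(1,\eta/2)$. Since $\phi$ is $1$-Lipschitz on $e\mathbb B$, the set $\phi(B(z,\nu))$ misses $X$. Since $F(X)\subset X$, so does $\alpha(B(z,\nu))$. ∎

### 4.2. The escape function

For a point $x$ in copy $w$ of Case 1, let $n(x,r)$ be the stopping time of $L_w^{-T}(x+r\mathbb B)$. In Case 2 let $n(x,r)$ be the stopping time of $x+r\mathbb B$. In both cases $n(x,r)=0$ for $r>\varepsilon_0$. We claim that
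$$n(\psi_jx,\theta r)\le n(x,r)+1\qquad\text{for }x\in\Omega_j,\ r\le2\varepsilon_0.\tag{15}$$

In Case 1 this follows from (12), because $\theta L_j^{-T}\mathbb B\supset\mathbb B$.

In Case 2 consider the map
$$\chi(z)=\frac{\psi_j(x+rz)-\psi_j(x)}{\theta r},\qquad z\in\mathbb B.$$
It fixes the origin, $\|D\chi\|$ is bounded by a constant less than $1$, and its derivatives of orders $2,\dots,k$ are $O_k(\varepsilon_0)$. By the chain rule, precomposing with $\chi$ preserves smallness once $\varepsilon_0$ is small enough. Since
$$F^m(x+rz)=F^{m+1}\big(\psi_j(x)+\theta r\chi(z)\big),$$
this proves (15).

*Proof of Lemma 3.* Let $h$ be so small that $Mh<\varepsilon_0$, and define
$$G(x)=\inf_{r\ge Mh}\Big(n(x,r)+\kappa\log\frac r{Mh}\Big).$$
Taking $r=Mh$ and using (13) gives $0\le G\le C_0\log(1/h)$. By (12), $n(y,r+|x-y|)\le n(x,r)$, and this gives part 1.

Let $x\in\Omega_j$. Choose $r\in[Mh,2\varepsilon_0]$ with
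$$n(x,r)+\kappa\log\frac r{Mh}\le G(x)+1.\tag{16}$$
By (12) and (15), $n(\psi_jx,r)\le n(x,r)+1$. Using the radius $r$ in the definition of $G(\psi_jx)$ gives part 2.

If $\theta r\ge Mh$, we may use the radius $\theta r$ instead. Then (11), (15) and (16) give $G(\psi_jx)\le G(x)-K_1$. So under the hypothesis of part 3 we must have $r<Mh/\theta$.

Let $J$ be the largest integer with $e^JM/\theta\le\rho$. If $J<2$ we take $\Theta(\rho)=0$. Otherwise, comparing (16) with the radius $e^Jr$ gives
$$n(x,r)-n(x,e^Jr)\le\kappa J+1.$$
The left side is the sum of the nonnegative numbers $n(x,e^ir)-n(x,e^{i+1}r)$, $0\le i<J$. At least $(J-1)/2$ of them are at most $2\kappa$. Call these indices good, and put $r_i=e^ir/h\in[1,\rho]$.

For a good index $i$, Lemma 4 gives a ball of radius $\nu r_ih$ which misses $Z$ and whose center lies within $r_ih$ of $x$. On the concentric ball of half the radius we have $\delta\ge\nu r_i/2$. The lower bound on $P$ gives
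$$\big(P_h*1_{\{\delta\ge\nu r_i/2\}}\big)(x)\ge c\,\nu^dr_i^{-1}.$$
Summing a geometric series, we have pointwise
$$\sum_{0\le i<J}\frac{\nu r_i}2\,1_{\{\delta\ge\nu r_i/2\}}\le2\min(\delta,\rho).$$
Therefore $\big(P_h*\min(\delta,\rho)\big)(x)\ge c\,\nu^{d+1}(J-1)$. The right side does not depend on $h$ and tends to infinity with $\rho$. This is part 3. ∎

## 5. Loose ends

### 5.1. Discrete baker's maps

Fix a base $p\ge2$, an alphabet $\mathcal A\subset\{0,\dots,p-1\}^d$, and a cutoff $\chi\in C_c^\infty(Q;[0,1])$, where $Q=(0,1)^d$. For $N$ divisible by $p$, the discrete baker's map on $\ell^2(\mathbb Z_N^d)$ is
$$B_N=\sum_{b\in\mathcal A}\mathsf F_N^*\Pi_b^*\,\chi_{N/p}\,\mathsf F_{N/p}\,\chi_{N/p}\,\Pi_b.$$
Here $\mathsf F_N$ is the unitary discrete Fourier transform, $\Pi_bv(j)=v(j+bN/p)$ for $j\in\{0,\dots,N/p-1\}^d$, and $\chi_{N/p}(j)=\chi(jp/N)$.

*Proof of the Corollary.* Put $h=1/(2\pi N)$. Let $B_h$ be the baker's map with $V_b=Q$ and
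$$\psi_b(x)=\frac{x+b}p,\qquad a_b(x,\xi)=\chi(x)\chi(p\xi-b),\qquad m_b(x)=e^{ib\cdot x/(ph)}.$$
Call an $L^2$-bounded family $u$ *interior* if $u=\operatorname{Op}_h(a)u+O(h^\infty)$ in Schwartz space, for some fixed $a\in C_c^\infty(Q\times Q)$. Let $R_Nu(j)=N^{-d/2}u(j/N)$ for $j\in\{0,\dots,N-1\}^d$. For interior $u$, Poisson summation gives
$$\|R_Nu\|=\|u\|+O(h^\infty),\qquad\mathsf F_NR_Nu=R_N\mathcal F_hu+O(h^\infty).\tag{17}$$
The function $u_b=p^{-d/2}\chi\cdot(u\circ\psi_b)$ is interior for the parameter $ph$, and $\chi_{N/p}\Pi_bR_Nu=R_{N/p}u_b$. Apply (17) to $u_b$ at size $N/p$, and to the interior family $B_hu$ at size $N$. This gives
$$B_NR_Nu=R_NB_hu+O(h^\infty).$$

Suppose that $B_Nv=\lambda v$, with $\|v\|=1$ and $|\lambda|\ge e^{-\beta/2}$, where $\beta$ comes from Theorem 2. The formula $v=\lambda^{-1}B_Nv$ writes $v=R_Nv'$, for a trigonometric polynomial $v'$ whose frequencies, divided by $N$, lie in a fixed compact subset of $Q$. By nonstationary phase, $v'$ is $O(h^\infty)$ away from $\operatorname{supp}\chi+\mathbb Z^d$. Multiplying $v'$ by a cutoff in $C_c^\infty(Q)$ equal to $1$ near $\operatorname{supp}\chi$, we obtain an interior $u$ with $R_Nu=v+O(h^\infty)$. Then $\|u\|=1+O(h^\infty)$ and $(B_h-\lambda)u=O(h^\infty)$. For large $N$ this contradicts (2). ∎

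### 5.2. Projective Schottky groups

We view the transfer operator as an open quantum map, as is done in one dimension in [1].

Identify each $W_\eta$ with a convex body in $\mathbb R^d$, using an affine chart whose hyperplane at infinity $H_\eta$ lies in $W^*_\zeta$ for some $\zeta\ne\eta$. After translation these bodies are disjoint. Let $W$ be their union, and define
$$\mathcal L_su(x)=\sum_{\gamma\in\mathcal S\setminus\{\eta^{-1}\}}|\det D\gamma(x)|^su(\gamma x),\qquad x\in W_\eta.$$
Each branch is a strict contraction for the Hilbert metrics. We use the following consequence of Ruelle's theory [13]. The operator $\mathcal L_s$ is nuclear on holomorphic functions near $W$, and its Fredholm determinant $\det(1-\mathcal L_s)$ equals $Z_\Gamma(s)$. In particular, if $Z_\Gamma(s)=0$, there is a smooth $u\ne0$ on $W$ with $\mathcal L_su=u$.

*Proof of Theorem 3.* **Step 1: the branches and cutoffs.** Let $w=\eta_1\cdots\eta_n$ be a reduced word, and let $\eta\neq\eta_n^{-1}$. The Jacobian of a projective map has the form
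$$|\det Dw(x)|=c_w|\ell_{H_w}(x)|^{-d-1},\qquad x\in W_\eta,$$
where $H_w=w^{-1}H_{\eta_1}$, and $\ell_H$ denotes an affine function defining the hyperplane $H$. The hyperplane $H_w$ lies in
$$\mathcal H_w=\eta_n^{-1}\cdots\eta_2^{-1}W^*_{\eta_1^{-1}}\subset W^*_{\eta_n^{-1}}.$$
So it stays a definite distance from $W_\eta$. Consequently all derivatives of $\log|\det Dw|$ are bounded, and $\|D^iw\|\le C_i\sup\|Dw\|$, uniformly in $w$. By the ping-pong inclusions, the sets $\mathcal H_v$ are disjoint for distinct reduced words $v$ of the same length, and $\mathcal H_w\subset\mathcal H_v$ if $w$ ends with $v$.

Fix $p$ so that $\|Dv\|\le\frac12$ for every branch $v:W_\eta\to W$ of $\mathcal L_s^p$. For $j=(v,\eta)$ put $V_j=\operatorname{int}W_\eta$ and $\psi_j=v$. These maps have disjoint images.

Choose $\varphi\in C_c^\infty(\operatorname{int}W;[0,1])$ equal to $1$ near every set $\gamma(W_\eta)$ with $\gamma\ne\eta^{-1}$. Let
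$$\Sigma_j=\big\{\big(x,\,-(d+1)\nabla\log|\ell_H|(x)\big):x\in W_\eta\cap\operatorname{supp}\varphi,\ H\in\mathcal H_v\big\}.$$
A hyperplane $H$ that misses $x$ is determined by $\nabla\log|\ell_H|(x)$. Hence the compact sets $\Sigma_j$ are disjoint. Choose $a_j\in C_c^\infty(V_j\times\mathbb R^d;[0,1])$ with disjoint supports and $a_j=1$ near $\Sigma_j$. Let $\beta_0$ be the gap that Theorem 2 assigns to these data.

**Step 2: a zero gives a quasimode.** The function $Z_\Gamma$ has no zeros for large $\operatorname{Re}s$, and its zeros are symmetric under conjugation. So it suffices to exclude zeros $s=\sigma+i/h$ with $\frac12-\beta\le\sigma\le C$ and $h$ small. Here $0<\beta<\frac12$ is to be chosen. Suppose that $\mathcal L_su=u$ and $\sup|u|=1$.

Differentiating $u=\mathcal L_s^pu$ gives, in supremum norms,
$$h^k\|D^ku\|\le C2^{-k}h^k\|D^ku\|+C_k\sum_{i<k}h^i\|D^iu\|,$$
with $C$ independent of $k$. For large $k$ we absorb the first term and interpolate. This gives $\|D^ku\|\le C_kh^{-k}$ for every $k$.

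Put $f=\varphi u$. The equation $u=\mathcal L_su$ shows that $|u|\ge c$ at some point of a set $\gamma(W_\eta)$. With the gradient bound, this gives $\|f\|_2\ge ch^{d/2}$. Moreover,
$$f=\sum_jf_j,\qquad f_j=1_{V_j}\,\varphi\,|\det D\psi_j|^s\,f\circ\psi_j.$$

In $f_j$ we substitute $u=\mathcal L_s^nu$, with $n=p\lceil\log_2(1/h)\rceil$. This writes $f_j$ as a sum of $O(h^{-C})$ terms
$$1_{V_j}\,\varphi\,|\det Dw|^\sigma\,(u\circ w)\,e^{\frac ih\log|\det Dw|},$$
where each word $w$ ends with $v$. All derivatives of $w$ are $O(h)$, so the amplitudes are bounded in every $C^k$. The phases are also bounded in every $C^k$, modulo constants, and over the supports of the amplitudes the graphs of their gradients lie in $\Sigma_j$. Nonstationary phase gives
$$\operatorname{Op}_h(a_j)^*f_j=f_j+O(h^\infty)_{L^2}.$$

Choose $C_1$ with $e^{-C_1}\le|\det D\psi_j|\le1$ for all $j$, and set
$$\lambda=e^{-C_1\beta},\qquad m_j=\lambda\,\varphi\,|\det D\psi_j|^{s-1/2}.$$
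Then $|m_j|\le1$, and the resulting baker's map satisfies $(B_h-\lambda)f=O(h^\infty)$. If $C_1\beta\le\beta_0/2$, this contradicts (2) for small $h$. ∎
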